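\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\s}{\mathbf s}
\newcommand{\del}{\partial}
\newcommand{\wh}{\widehat}
\newcommand{\x}{\times}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\tb}{tb}

\title{Ozsv\'ath--Szab\'o Homologies and\\
Stein Fillings of Surgeries on Knots}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that for every knot $K\subset S^3$ of genus at least two, all
surgeries on $K$ with sufficiently small negative coefficient bound Stein
domains. In particular, all but finitely many of the homology spheres
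obtained by surgery on $K$ are Stein fillable with one of their
orientations. The result follows from a criterion, valid for knots in any
homology sphere, which deduces Stein fillability from an equality of ranks
of Ozsv\'ath--Szab\'o homology groups. For a large class of composite knots
we show that every coefficient in $[-\frac14,0)$ works.
\end{abstract}

\section{Introduction}

A closed, oriented 3--manifold is \emph{Stein fillable} if it is the
oriented boundary of a Stein domain. It is a basic problem to decide which
manifolds $S^3_r(K)$, obtained by $r$--surgery on a knot $K\subset S^3$,
have this property. By the work of Eliashberg and Gompf~\cite{El,Go} it
holds when $r$ is smaller than the maximal Thurston--Bennequin number of
$K$. That number can be arbitrarily negative. For coefficients near zero the
following is known.

\begin{thm}[\cite{LWZ,LR}]\label{t:known}
Let $K\subset S^3$ be a nontrivial knot. For every $r<0$ the manifold
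$S^3_r(K)$ carries a contact structure with nonzero Ozsv\'ath--Szab\'o
invariant. For $|r|$ sufficiently small it carries a cooriented taut
foliation.
\end{thm}

Taut foliations give symplectically fillable contact
structures~\cite{ET,Bo,KR}, but they do not give Stein structures. The
difference is already visible on small surgeries on the trefoil, which carry
strongly fillable contact structures without Stein fillings
(Ghiggini~\cite{Gh}, Lisca--Stipsicz~\cite[Theorem~1.8]{LS}). If $K$ is
fibered then $S^3_{-1/n}(K)$ is Stein fillable for large $n$, because its
monodromy becomes a product of right--handed Dehn twists~\cite{LP,AO}. Our
main result removes the assumption that $K$ is fibered.

\begin{thm}\label{t:main}
Let $K\subset S^3$ be a knot of genus at least two. There is an integer
$n_K\ge1$ such that $S^3_r(K)$ is Stein fillable for every rational
$r\in[-\frac1{n_K},0)$. Each of these manifolds bounds Stein domains of
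arbitrarily large Euler characteristic.
\end{thm}

Applying this to $K$ and to its mirror image, we see that all but finitely
many of the homology spheres $S^3_{1/n}(K)$, $n\in\Z$, bound a Stein domain
when suitably oriented. Theorem~\ref{t:main} is a special case of the
following criterion. Floer homology is taken with $\Z/2\Z$--coefficients.

\begin{thm}\label{t:criterion}
Let $K$ be a knot of genus $g\geq2$ in an integral homology sphere $Y$.
Suppose that $Y_0(K)$ is irreducible and that
\begin{equation}\label{e:rank}
\dim HF^+(Y_0(K),[g-1])=\dim\wh{HFK}(Y,K,g).
\end{equation}
Then the conclusions of Theorem~\ref{t:main} hold for the surgeries
$Y_r(K)$. Moreover, if $R$ is a minimal genus Seifert surface for $K$, then
for all large $n$ it is the ribbon of a Legendrian graph in a Stein fillable
contact structure on $Y_{-1/n}(K)$.
\end{thm}

Equation~\eqref{e:rank} holds whenever $Y$ is OSz--simple in the sense
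of~\cite{LS}, that is, when $HF_{red}(Y)=0$. We do not assume that $Y$
itself is fillable, or even that it carries a tight contact structure.

For many composite knots the range of coefficients can be made independent
of the knot.

\begin{thm}\label{t:sum}
Let $K=K_1\#K_2\subset S^3$, where each $K_i$ has genus at least two or is a
nontrivial fibered knot. Then $S^3_r(K)$ is Stein fillable for every
rational $r\in[-\frac14,0)$.
\end{thm}

\begin{rem}
Our argument gives no uniform bound on $n_K$ in general. It does not cover
positive coefficients, or nonfibered knots of genus one.
\end{rem}

Lisca and Stipsicz~\cite{LS} build Stein cobordisms by cutting a contact
manifold along tori and regluing by positive words in the mapping class
group. They combine this with OSz--simplicity to show that Giroux torsion
kills the contact invariant, a statement later proved in general
in~\cite{GHV}. We use the same kind of cobordism to construct fillings. We
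cut and reglue along a sequence of larger and larger surfaces until the knot
exterior becomes fibered, and we show that each step can be undone by Stein
handles after enough twisting along the knot.

The idea of reaching a fibered manifold by cutting and regluing is Gabai's
\emph{internal hierarchy}. Ni~\cite{Ni2} worked it out and applied it to
Floer simple knots, and Equation~\eqref{e:rank} is a simplicity condition of
that type on the dual knot in $Y_0(K)$. Our induction on the rank of sutured
Floer homology follows Juh\'asz~\cite{Ju2}. The main new step is
Proposition~\ref{p:key}, which carries Stein fillability back along the
hierarchy. It uses a cabling construction related to that of Baker, Etnyre
and Van Horn-Morris~\cite{BEV}.

Section~\ref{s:floer} collects the facts we need about sutured manifolds and
Floer homology. Section~\ref{s:aux} contains the contact topology.
Theorems~\ref{t:main} and~\ref{t:criterion} are proved in
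Section~\ref{s:proofs}, and Theorem~\ref{t:sum} in Section~\ref{s:sum}.

\section{Sutured manifolds and Ozsv\'ath--Szab\'o homologies}\label{s:floer}

\subsection*{Sutured manifolds}

We use the terminology of~\cite[\S2]{Ju2}. The boundary of a sutured
manifold $N$ is $R_+\cup\gamma\cup R_-$, and we call the annuli of $\gamma$
the sutures. A boundary component of a decomposing surface which lies in
$\gamma$ is always oriented like $\del R_+$. We write $I=[0,1]$. We shall
use three standard facts.

\begin{itemize}
\item[(S1)] If a decomposition of a balanced sutured manifold $N$ is taut,
then $N$ is taut. The converse holds for decompositions along product disks
and incompressible product annuli~\cite[\S3]{Ga1}.
\item[(S2)] Let $N$ be taut and let $0\ne\alpha\in H^1(N;\Z)$ vanish on every
suture. Then $\alpha$ is dual to a surface which gives a taut decomposition
and meets each component of $R_\pm$ in parallel, coherently oriented,
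nonseparating closed curves~\cite[Lemma~0.7]{Ga2}.
\item[(S3)] A taut $N$ can be decomposed along disjoint incompressible
product annuli into \emph{reduced} pieces, in which every incompressible
product annulus is parallel to a suture~\cite[\S2]{Ju2}.
\end{itemize}

A \emph{horizontal surface} is an incompressible decomposing surface without
closed components which has the same boundary, homology class and Euler
characteristic as $R_+$. It may be disconnected. If every horizontal surface
is parallel to $R_+$ or $R_-$, then $N$ is \emph{horizontally prime}.

Put $h(N)=\dim SFH(N)$. The \emph{support} of $N$ is the set of relative
spin$^c$ structures in which $SFH(N)$ is nonzero. We apply Juh\'asz's
decomposition theorem to the following \emph{nice} surfaces: product disks;
suitably oriented product annuli with at least one end nonzero in
$H_1(R_\pm)$; and surfaces without closed components which meet each
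component of $R_\pm$ in parallel, coherently oriented, homologically
nontrivial closed curves.

\begin{thm}[\cite{Ju1,Ju2}]\label{t:juhasz}
Let $N$ be a balanced sutured manifold such that $\chi(R_+)=\chi(R_-)$ on
each boundary component.
\begin{enumerate}
\item If $N$ is taut and $H_2(N)=0$ then $h(N)\ge1$, with equality exactly
for products. The number $h$ is unchanged by decomposition along a product
disk, is multiplicative under decomposition along a horizontal surface, and
doubles when a suture is replaced by three parallel ones.
\item Let $N'$ be the result of decomposing $N$ along a nice surface $S$.
There is a constant $c(S)$ such that $\langle c_1(\s),S\rangle\ge c(S)$ on
the support of $N$, and $SFH(N')$ is the sum of the groups $SFH(N,\s)$ for
which equality holds. Equality holds if $\s$ is represented by a vector
field which is nowhere the negative normal of $S$. There is a map from the
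support of $N'$ to that of $N$ which is affine over $H_1(N')\to H_1(N)$.
\item If $N$ is taut, reduced and horizontally prime and $H_2(N)=0$, then the
differences of elements of its support span $H_1(N;\Q)$.
\end{enumerate}
\end{thm}

In (2) the Chern class is taken relative to a fixed boundary trivialization.

\subsection*{Blocks and their closures}

\begin{defn}
A \emph{block} is a connected, taut, balanced sutured manifold $N$ with
$H_2(N;\Z)=0$, such that $R_+$ and $R_-$ are connected of genus at least
two. We denote by $\wh N$ the result of attaching 2--handles to $N$ along
all the sutures.
\end{defn}

Gluing $R_+$ to $R_-$ by an orientation--preserving diffeomorphism $f$ gives
a manifold $X$ bounded by tori. It contains a properly embedded surface $T$,
the image of $R_\pm$. Filling each torus along the slope of $\del T$ gives a
closed manifold $\wh X$ and a closed surface $\wh T$. Let $\eta\subset\wh X$
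be the union of the cores of the solid tori, oriented to meet $\wh T$
positively. Cutting $\wh X$ along $\wh T$ gives $\wh N$.

Let $\Lambda$ be the Novikov field over $\Z/2\Z$ in a variable $u$. We write
$HF^+(\wh X|\wh T;\eta)$ for the Floer homology with $\Lambda$--coefficients
twisted by $\eta$, summed over the spin$^c$ structures with
$\langle c_1(\s),\wh T\rangle=\chi(\wh T)$. We use the same notation for
$\wh{HF}$.

\begin{thm}[\cite{KM,KLT}]\label{t:excision}
The number $\hat h(N)=\dim_\Lambda HF^+(\wh X|\wh T;\eta)$ does not depend
on $f$. It is multiplicative when two blocks are stacked, and it equals $1$
if $\wh N$ is a product. Moreover,
$\dim_\Lambda\wh{HF}(\wh X|\wh T;\eta)=2\hat h(N)$.
\end{thm}

The first two sentences are the excision theorem with local coefficients and
the computation for mapping tori in~\cite[\S\S3--4]{KM}, transferred to
Heegaard Floer homology by~\cite{KLT}. The last one says that $U$ acts as
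zero on $HF^+(\wh X|\wh T;\eta)$. To see this, apply excision to
$\wh X\sqcup(\wh T\x S^1)$. The excision cobordism is connected, so $U$ can
be computed on the second factor. That factor has dimension one and $U$ is
nilpotent on it.

Let $b$ be the number of tori in $\del X$, and put two sutures parallel to
$\del T$ on each of them. For a spin$^c$ structure $\s$ on $\wh X$, let
$m(\s)$ be the dimension of the part of $SFH(X)$ whose relative spin$^c$
structures extend to $\s$. Here we extend vector fields over the solid tori
so that they are positively transverse to the interiors of the meridian
disks. Set
\[
\hat m(\s)=2^{b-1}\dim_\Lambda\wh{HF}(\wh X,\s;\eta).
\]

\begin{lem}\label{l:ineq}
We have $\hat m(\s)\le m(\s)$ for every $\s$. Let $\Sigma\subset X$ be a
connected surface which meets each boundary torus in a positive number of
curves parallel to $\del T$, oriented like $\del T$. If $m(\s)\neq0$ then
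\begin{equation}\label{e:adj}
\langle c_1(\s),\wh\Sigma\rangle\ge\chi(\wh\Sigma).
\end{equation}
If $X$ cut along $\Sigma$ is a block $M$, then the sums of $m(\s)$ and of
$\hat m(\s)$ over the $\s$ giving equality in~\eqref{e:adj} are $2^bh(M)$ and
$2^b\hat h(M)$. In particular, $\hat h\le h$ for every block.
\end{lem}

\begin{proof}
Take a Heegaard diagram for the link $\eta$, with $b$ basepoints $w$ and $b$
basepoints $z$, admissible with respect to the $w$'s. Label them so that the
$w$'s give the above extension of spin$^c$ structures. Count disks which
avoid the $w$'s, with weight $u^{n_z}$. For each $\s$ this defines a finitely
generated free complex over $\Z/2\Z[u]$. Its homology has dimension $m(\s)$
at $u=0$, and dimension $\hat m(\s)$ over $\Lambda$. The rank of the
differential cannot increase when we set $u=0$, so $\hat m(\s)\le m(\s)$.

Place $\del\Sigma$ in $R_+(X)$. Then $\Sigma$ is nice. A vector field which is
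nowhere the negative normal of $\Sigma$ extends to one with the same property
along $\wh\Sigma$, and so gives equality in~\eqref{e:adj}. Thus the affine
functions $\langle c_1,\Sigma\rangle-c(\Sigma)$ and
$\langle c_1,\wh\Sigma\rangle-\chi(\wh\Sigma)$ have a common zero. They have
the same linear part, hence they coincide. Decomposing $X$ along $\Sigma$
gives $M$ with $b$ of its sutures tripled. The lemma now follows from
Theorems~\ref{t:juhasz} and~\ref{t:excision}.
\end{proof}

\begin{defn}
A block $N$ is \emph{simple} if $\wh N$ is irreducible and $\hat h(N)=h(N)$.
\end{defn}

\section{Auxiliary results}\label{s:aux}

\subsection*{Positive mapping classes}

Let $T$ be a compact, connected surface with nonempty boundary, and let
$\Mod(T)$ be its mapping class group relative to the boundary. Denote by
$t_c$ the right--handed Dehn twist along $c$, and by $\Delta$ the product of
the twists along the boundary components. Call a mapping class
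\emph{positive} if it is a product, possibly empty, of right--handed twists.
Write $\varphi\ge\psi$ if $\varphi\psi^{-1}$ is positive. This relation is
invariant under left and right multiplication. So inequalities can be
multiplied, and a positive word dominates any word obtained from it by
deleting letters. If $\varphi$ is positive and $\varphi(a)=a'$, then
$\varphi=t_{a'}^kt_a^{-k}\cdot t_a^k\varphi t_a^{-k}$, and hence
\begin{equation}\label{e:move}
\varphi\ge t_{a'}^k\,t_a^{-k}\qquad\text{for all }k\in\Z.
\end{equation}
This trick comes from~\cite{DKP}. The next lemma is essentially contained
in~\cite{DKP,BMV}. We include a short proof.

\begin{lem}\label{l:positive}
Suppose that $T$ has genus at least two. There is a $C$ such that
$\Delta^C\ge t_a^k$ for all nonseparating curves $a$ and all $k$.
Consequently, for every $\varphi\in\Mod(T)$ and all large $n$, the class
$\Delta^n\varphi$ has arbitrarily long positive factorizations.
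\end{lem}

\begin{proof}
Extend $a$ to a chain $a,b,c$ whose neighbourhood has nonseparating boundary
curves $d_1,d_2$. Then $t_{d_1}t_{d_2}=(t_at_bt_c)^4\ge t_a^4$. Choose
products $\varphi_i$ of nonseparating right--handed twists with
$\varphi_i(a)=d_i$. By~\eqref{e:move},
\[
\varphi_1\varphi_2\ge(t_{d_1}t_{d_2})^k\,t_a^{-2k}\ge t_a^{2k}
\qquad(k\ge0).
\]
Since $\Delta$ is central and nonseparating twists are conjugate, it is
enough to show that some power of $\Delta$ dominates one such twist.

If $\del T$ is connected, this follows from the chain relation. Otherwise let
$\delta$ cut off a pair of pants containing two boundary components, and let
$T^-$ be the rest of $T$, with boundary multitwist $\Delta_-$. Choose
nonseparating curves $e,e'\subset T^-$ which bound a pair of pants with
$\delta$. The lantern relation gives $\Delta t_et_{e'}\ge\Delta_-$. By
induction the lemma holds for $T^-$, with constant $C_-$. For $n=3C_-$ we get
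\[
\Delta^nt_e^nt_{e'}^n\ge\Delta_-^n\ge t_e\,t_e^nt_{e'}^n,
\]
so $\Delta^n\ge t_e$. The last statement follows because nonseparating twists
generate $\Mod(T)$.
\end{proof}

\subsection*{Ribbons}

Let $T$ be a compact, connected, oriented surface with boundary in a closed,
oriented 3--manifold $Y$. We say that the pair $(Y,T)$ is \emph{Stein} if
$T$ is isotopic to the ribbon of a Legendrian graph for some Stein fillable
contact structure on $Y$. In this case a copy of $T$ is the positive region
of a convex surface. So any graph in $T$ whose complementary regions all meet
$\del T$ can be made Legendrian, with the framing given by $T$~\cite{Ho}. The
following operations produce Stein pairs from Stein pairs.

\begin{itemize}
\item[(R1)] Attach an oriented band to $T$, running once over a Stein
1--handle. This adds a product 1--handle to the complementary sutured
manifold. The band may also join two different pairs.
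\item[(R2)] Cut along $T$ and reglue by a positive mapping class. By the
chain relation we may assume that its twist curves are nonzero in $H_1(T)$.
The operation is then Legendrian surgery along curves on parallel copies of
$T$; compare~\cite[Proposition~3.1]{LS}.
\item[(R3)] Replace $T$ by a connected subsurface whose complementary regions
all meet $\del T$.
\item[(R4)] Given two pairs and an identification of their surfaces, cut
along both surfaces and reglue crosswise. Keep one of the two resulting
copies of the surface. This is Avdek's Liouville connected sum, which is
realized by Weinstein handles~\cite{Av}.
\end{itemize}

A \emph{closure} of a block $N$ is a pair $(Y,T)$ whose complementary sutured
manifold is $N$. It is obtained from a gluing map $f$ which matches the two
boundary circles of each suture, by filling each torus of $\del X$ along a
slope which meets $\del T$ once. Any two closures differ by regluing along
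$T$ by an element of $\Mod(T)$.

\begin{defn}
A block is \emph{fillable} if one of its closures is Stein.
\end{defn}

Products are fillable, as the open book with trivial monodromy shows. By
(R4), a block obtained by stacking two fillable blocks is fillable.

\subsection*{The inductive step}

A decomposing surface $S$ in a block $N$ is \emph{admissible} if
\begin{itemize}
\item it gives a taut decomposition $N\rightsquigarrow N'$;
\item $S\cap R_\pm$ is a single nonseparating closed curve $a_\pm$;
\item each component of $S$ contains $a_+$ or $a_-$.
\end{itemize}
The other components of $\del S$ lie in $\gamma$.

Given such an $S$, choose a gluing map which matches the boundary circles of
each suture and closes $S$ up to an oriented surface $\overline S\subset X$.
Let $a\subset T$ be the image of $a_\pm$. Choose a collar $T\x I$ which meets
$\overline S$ in $a\x I$, and let
\[
T'=(T\x\{0\})+(T\x\{1\})+\overline S
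\]
be the oriented cut--and--paste sum. If $L$ denotes $T$ cut along $a$, then
\[
T'=(L\x\{0\})\cup(a\x I)\cup(L\x\{1\})\cup S .
\]
This surface is connected and has genus at least two. It has at least two
boundary components on each torus of $\del X$. Cutting $X$ along $T'$ gives
\[
N_S=N'\cup(L\x I),
\]
where the \emph{layer} $L\x I$ is attached along the two sutures of $N'$
created by $a_+$ and $a_-$. Since $L$ has further boundary components, $N_S$
is obtained from $N'$ by attaching product 1--handles. Also, $H_2(N')$ injects
into $H_2(N)=0$, because $H_2(S)=0$. Therefore $N_S$ is a block, and
\begin{equation}\label{e:drop}
h(N_S)=h(N')\le h(N).
\end{equation}

\begin{prop}\label{p:key}
If $N_S$ is fillable, then $N$ is fillable.
\end{prop}

\begin{proof}
We shall construct a closure $(Y,T)$ of $N$ and a surface $F\subset Y$ which
contains $T'$ and an isotopic copy of $T$. We then show that $(Y,F)$ is Stein.

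\emph{Step 1: $T$ lies in the union of $T'$ and one band.} Let $\delta$ be a
component of $\del T$. Let $E\subset L$ be a regular neighbourhood of the union
of one copy of $a$ and an arc joining it to $\delta$. We take the copy of $a$
along which $L\x\{1\}$ is attached to $a\x I$ in $T'$. The frontier of $E$ in
$L$ is an arc $e$ with both ends on $\delta$. Lifting $E$ from level $0$ to
level $1$ isotopes $T$ to
\[
\bigl((L\setminus E)\x\{0\}\bigr)\cup(a\x I)\cup(E\x\{1\})\cup(e\x I).
\]
The first three pieces lie in $T'$. Remove the rectangle $e\x I$, except for a
small part near one end of $e$. This cuts a slit into the surface from its
boundary, so it does not change the isotopy class in any filling of $X$. Push
the remaining part of the rectangle across $\del X$. It becomes a
half--twisted band joining the consecutive components $\delta\x\{0\}$ and
$\delta\x\{1\}$ of $\del T'$. The two ends of $e$ give the two signs of the
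half twist, because along $\delta$ the region $E$ follows one end and precedes
the other. Hence, for either sign, $T$ is isotopic to a subsurface $T^\flat$
of the union of $T'$ and such a band.

\emph{Step 2: construction of $(Y,F)$.} Consider a torus of $\del X$ which
contains $w$ components of $\del T'$. Let $J\subset S^3$ be the closure of the
braid $\sigma_1\cdots\sigma_{w-1}$ or of its mirror image, and let $A$ be the
braid axis. The knot $J$ bounds a disk made of $w$ parallel disks and $w-1$
half--twisted bands between consecutive ones. Let $V$ be the exterior of $A$,
a solid torus, and let $D$ be the intersection of this disk with $V$. Then $D$
is a disk with $w$ holes, and the holes are bounded by longitudes of $V$.

The link $J\cup A$ is the $(2,\pm2w)$ torus link, whose components can be
interchanged. So $V\setminus J$ fibers with fiber $D$. For one of the two
choices of $J$, the monodromy is the positive braid
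$\sigma_1\cdots\sigma_{w-1}$, up to twists along the holes. Make this choice,
and glue $V$ to $X$ so that the holes of $D$ match $\del T'$. On the torus
containing $\delta$, arrange that a band of $D$ joins $\delta\x\{0\}$ to
$\delta\x\{1\}$.

Doing this for all the tori gives a closed manifold $Y$ and a surface
\[
F=T'\cup D_1\cup\dots\cup D_b\subset Y .
\]
Each meridian meets $\del T$ once, so $(Y,T)$ is a closure of $N$. By Step~1
we have $T^\flat\subset F$. Every region of $F\setminus T^\flat$ meets
$\del F$. Indeed, each component of $S$ is attached to $E\x\{0\}$ or to
$(L\setminus E)\x\{1\}$, and these two surfaces are attached to the $D_i$'s.
By (R3) it remains to show that $(Y,F)$ is Stein.

\emph{Step 3: $(Y,F)$ is Stein.} The sutured complement of $F$ is
$N_S\cup\bigcup_i(D_i\x I)$. Take a Stein closure $(Y_1,T')$ of $N_S$. The
surface $F$ is obtained from $T'$ by attaching bands, so (R1) gives a Stein
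pair $(Y_2,F)$ with this same sutured complement. In it, each $D_i\x I$ is
closed up by the identity. Thus $Y$ is obtained from $Y_2$ by regluing along
$F$ by a class $\Phi\in\Mod(F)$ which preserves $T'$ and acts on each $D_i$ as
a product of right--handed half twists, up to twists along the holes.

Each of these half twists is the restriction of a positive element of
$\Mod(F)$. Indeed, suppose that it interchanges the holes bounded by $c$ and
$c'$ along an arc in $D_i$. Complete the arc to a simple closed curve $x$,
using an arc in the connected surface $T'$. A neighbourhood of
$c\cup x\cup c'$ is the double cover of a disk branched at four points, and
$t_xt_ct_{c'}t_x$ is the lift of $\sigma_2\sigma_1\sigma_3\sigma_2$. This
braid interchanges the arcs under $c$ and $c'$ by a right--handed half twist.
The complement of these two arcs lifts to two pairs of pants, one of which is
the intersection of the neighbourhood with $D_i$. So $t_xt_ct_{c'}t_x$ acts on
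$D_i$ as required, and it acts trivially on the other $D_j$'s.

It follows that $\Phi=\varphi\rho$, with $\rho$ positive and
$\varphi\in\Mod(T')$. Let $\Delta'$ be the boundary multitwist of $T'$. By
Lemma~\ref{l:positive}, $(\Delta')^n\Phi$ is positive for large $n$. Replacing
$\Phi$ by $(\Delta')^n\Phi$ only changes the gluing maps of the solid tori by
twists along $\del T'$, and Step~2 allows any such choice. So we may assume
that $\Phi$ is positive, and then $(Y,F)$ is Stein by (R2).
\end{proof}

\section{Proofs of Theorems~\ref{t:main} and~\ref{t:criterion}}
\label{s:proofs}

We first produce admissible surfaces and check that simplicity is inherited.

\begin{lem}\label{l:surface}
Let $N$ be a block, and suppose that $\alpha\in H^1(\wh N;\Z)$ restricts to a
primitive class on each component $\wh R_\pm$ of $\del\wh N$. Then there is an
admissible surface whose dual class in $H^1(\wh N;\Z)$ agrees with $\alpha$ on
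$\del\wh N$.
\end{lem}

\begin{proof}
By primitivity, the surface given by (S2) meets each of $R_\pm$ in one curve.
Discard the components which miss these two curves. The decomposition along
the remaining ones is taut by (S1).
\end{proof}

\begin{lem}\label{l:simple}
Let $N$ be a simple block. If $S$ is admissible, then $N_S$ is simple. A
connected horizontal surface cuts $N$ into two simple blocks.
\end{lem}

\begin{proof}
We apply Lemma~\ref{l:ineq} to the manifold $X$ which contains $T$ and $T'$.
Since $h(N)=\hat h(N)$, we have $m(\s)=\hat m(\s)$ for every $\s$ giving
equality in~\eqref{e:adj} for $T$. Now let $\s$ give equality for $T'$. If
$m(\s)=0$ then $\hat m(\s)=0$. Otherwise \eqref{e:adj} holds for $T$ and for
$T+\overline S$. The sum of these two inequalities is the one for $T'$, so both
are equalities, and again $m(\s)=\hat m(\s)$. Summing over $\s$ gives
$h(N_S)=\hat h(N_S)$.

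Since $\hat h(N)$ and $\hat h(N_S)$ are nonzero, the adjunction inequality
shows that $\wh T$ and $\wh{T'}$ are incompressible in $\wh X$. So $\wh X$ is
irreducible, because $\wh N$ is. Therefore $\wh{N_S}$ is irreducible.

For the pieces $N_1,N_2$ of a horizontal decomposition we have
$h(N_1)h(N_2)=\hat h(N_1)\hat h(N_2)\ne0$. As $\hat h\le h$, this gives
$h(N_i)=\hat h(N_i)$. Irreducibility follows as before.
\end{proof}

The next definition provides a product region with a handle, and rules out
disconnected horizontal surfaces.

\begin{defn}
Let $\gamma_0$ be a suture of a block $N$. A \emph{stray surface} is a
connected decomposing surface $H$ with
$\emptyset\ne\del H\subset\gamma\setminus\gamma_0$ which gives a taut
decomposition. We say that $N$ is \emph{marked} if there are no stray surfaces,
and $\gamma_0$ lies in a product region $P_0\x I$ cut off by one product
annulus, where $P_0$ is a torus with two holes.
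\end{defn}

In $N_S$ we always take $\gamma_0$ and $P_0\x I$ inside the layer. This is
possible because $L$ has positive genus.

\begin{lem}\label{l:marked}
\begin{enumerate}
\item In a marked block every horizontal surface is connected, and cuts the
block into two marked blocks.
\item Let $S$ be admissible in a block $N$. Every stray surface of $N_S$ is
isotopic to a surface $H\subset N\setminus S$ with $\del H\subset\gamma$ which
gives a taut decomposition of $N$.
\item If $N$ is marked and $S\cdot d=\pm1$ for a simple closed curve
$d\subset P_0$, then $N_S$ is marked.
\end{enumerate}
\end{lem}

\begin{proof}
(1) A horizontal decomposition is taut. By (S1), a component of the surface
which misses $\gamma_0$ would be stray. The region $P_0\x I$ is a
neighbourhood of the union of $\gamma_0$ and two product disks. After an
isotopy the horizontal surface meets each disk in one arc, so both pieces
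contain a copy of $P_0\x I$. By (S1), a stray surface in a piece would be
stray in the whole block.

(2) Let $H$ be stray. Its intersection number with a vertical arc
$\{p\}\x I\subset L\x I$ does not depend on $p$. On a suture of the layer, this
number counts the components of $\del H$ lying there. So $\del H$ misses all
the sutures of the layer. As $H$ is incompressible, it can be isotoped off the
product disks which cut $N_S$ down to $N'$. It then gives a taut decomposition
of $N'$. The decompositions along the disjoint surfaces $S$ and $H$ commute,
so the claim follows from (S1).

(3) Let $H$ be as in (2), with $k$ boundary components on the marked suture of
$N$. The intersection of $H$ with the annulus $d\x I$ is homologous to
$\pm kd$. It is disjoint from $S$, so $k=0$. Then $H$ is stray in $N$, which is
impossible.
\end{proof}

\begin{prop}\label{p:marked}
Every marked simple block $N$ is fillable.
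\end{prop}

\begin{proof}
Applying (S3) to the complement of $P_0\x I$, we write
\[
N=G\cup(\Pi\x I),
\]
where the two parts meet along incompressible product annuli, each component of
$G$ is reduced and is not a product, and $P_0\subset\Pi$. (Between two adjacent
nonproduct pieces we insert a thickened annulus.) Let $P$ be the component of
$\Pi$ containing $P_0$. Choose simple closed curves $c_1,d\subset P_0$ which
meet once. We use induction on $h(N)$ and, for fixed $h(N)$, on the number of
components of $\Pi$. If $G$ is empty then $N$ is a product, so we assume that
$G\neq\emptyset$.

\medskip
\emph{Case 1: $N$ is not horizontally prime.} By Lemmas~\ref{l:simple}
and~\ref{l:marked}, $N$ is obtained by stacking two marked simple blocks,
neither of which is a product. By Theorem~\ref{t:juhasz}(1) both have smaller
$h$. They are fillable by induction, and hence so is $N$.

\medskip
\emph{Case 2: a component $\Pi_0\ne P$ of $\Pi$ contains a simple closed curve
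$c_0$ which is nonseparating in $R_+$ or in $R_-$.} Orient $c_0$ so that in
$R_+$ its left side can be joined to the left side of $c_1$, and in $R_-$ its
right side can be joined to the right side of $c_1$, by arcs with interiors
disjoint from $c_0\cup c_1$. This is possible because $d$ connects the two
sides of $c_1$, and $c_0$ separates at most one of $R_\pm$. The curves and the
arcs determine pairs of pants $Q_\pm\subset R_\pm$, bounded by $c_0$, $c_1$ and
a third curve $a_\pm$. Push
\[
S=Q_+\cup\bigl((c_0\cup c_1)\x I\bigr)\cup Q_-
\]
into $N$, keeping its boundary $a_+\cup a_-$ fixed. Orient $S$ to agree with
$R_\pm$ along $Q_\pm$. Since $a_\pm\cdot d=\pm1$, the curves $a_\pm$ are
nonseparating.

Decomposing along $S$ cuts $\Pi\x I$ along the two annuli. It also attaches the
region $Q_+\x I$ lying between $S$ and $R_+$ to their right sides, and the
region $Q_-\x I$ to their left sides. The result is taut by (S1), so $S$ is
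admissible. We have $N_S=G\cup(\Pi'\x I)$, where $\Pi'$ consists of $\Pi$ cut
along $c_0\cup c_1$, together with $Q_+$, $Q_-$ and $L$. In $\Pi'$ the surfaces
$P$, $\Pi_0$, $Q_\pm$ and $L$ have merged into one component. The block $N_S$ is
simple and marked, it satisfies~\eqref{e:drop}, and $\Pi'$ has fewer components
than $\Pi$. So $N_S$ is fillable, and Proposition~\ref{p:key} applies.

\medskip
\emph{Case 3: $N$ is horizontally prime, and every simple closed curve in
$\Pi\setminus P$ separates both $R_+$ and $R_-$.} In particular
$\Pi\setminus P$ is planar.

\smallskip
\emph{Claim. If a class $\beta\in H^1(N;\Z)$ is nonzero on $G$, then it is
nonzero on the difference of two elements of the support of $N$.}

Let $G_0$ be a component of $G$ on which $\beta\neq0$. A horizontal surface in
$G_0$ extends to one in $N$, by adding a pushed--in copy of the rest of $R_+$.
One side of the extension is a product, so one side of the original surface is
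a product. Thus $G_0$ is horizontally prime. It is also taut and reduced, and
$H_2(G_0)=0$. By parts (2) and (3) of Theorem~\ref{t:juhasz}, it suffices to
show that $G$, together with a product, can be reached from $N$ by nice
decompositions.

The piece $P\x I$ contains $\gamma_0$, so it can be removed by decomposing along
product disks. Let $A$ be one of the annuli between $G$ and
$(\Pi\setminus P)\x I$. We show that one end of $A$ is nonzero in $H_1(R_\pm)$.
This property persists when $R_\pm$ is cut, so we can then decompose along
these annuli one at a time.

Suppose instead that the ends of $A$ bound subsurfaces $U_\pm$ in the interior
of $R_\pm$. If $U_+$ and $U_-$ lay on opposite sides of $A$, then the closed
surface $U_+\cup A\cup U_-$, pushed into $N$, would meet a vertical arc next to
$A$ exactly once. Since $\del N$ is connected, this contradicts $H_2(N)=0$. So
they lie on the same side, and $A$ cuts off a sutured manifold $N_A$ whose only
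suture is $A$. It contains a component of $G$, since $\Pi\setminus P$ is planar
and has no disk components. The other side contains $P\x I$ and the components
of $G$ adjacent to it. Therefore $(R_+\setminus U_+)\cup A\cup U_-$ gives a
horizontal surface, neither side of which is a product. This contradiction
proves the Claim.

\smallskip
Let $\wh\Pi$ and $\wh P$ be obtained from $\Pi$ and $P$ by capping off the
boundary components which lie on $\gamma$. Let $B\subset\wh N$ be the closure of
the complement of $\wh P\x I$.

Suppose that $\del B$ is a union of spheres. Then the curves of $\del\wh P$ are
nullhomotopic in $\wh N$. By incompressibility they bound disks in $\wh R_+$ and
in $\wh R_-$. These disks lie outside $\wh P$, which has positive genus. Since
$\wh N$ is irreducible, $B$ is a union of copies of $D^2\x I$, and $\wh N$ is a
product. Hence $h(N)=\hat h(N)=1$, so $N$ is a product and is fillable.

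Otherwise, by Poincar\'e duality, there are $x\in H_1(\del B)$ and
$\alpha\in H^1(B;\Z)$ with $\alpha(x)\ne0$. The values of $\alpha$ on the curves
of $\del\wh P$ sum to zero, and $\wh P$ is connected. So $\alpha$ extends over
$\wh N$, and we can choose the extension with $\alpha(d)=1$. It is then
primitive on $\wh R_\pm$. Lemma~\ref{l:surface} gives an admissible surface $S$
whose dual class $\beta$ agrees with $\alpha$ on $\del\wh N$.

We show that $\beta$ is nonzero on $G$. The class $x$ is represented by arcs in
$\wh R_\pm$ and vertical arcs in $\del\wh P\x I$, with as many going up as going
down. As $\wh P$ is connected, the vertical arcs can be slid together and
cancelled. So $x$ is homologous in $\wh N$ to a cycle in $\del\wh N$. If $\beta$
vanished on $G$, it would be dual to $c\x I$ for a 1--cycle $c\subset\wh\Pi$. The
part of $c$ outside $\wh P$ is nullhomologous in both $\wh R_+$ and $\wh R_-$. So
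on $\del\wh N$ the class $\alpha$ would agree with the dual of
$(c\cap\wh P)\x I$. That class vanishes on $B$, and we would get $\alpha(x)=0$,
a contradiction.

By the Claim, $\langle c_1(\s),S\rangle$ is not constant on the support of $N$.
Theorem~\ref{t:juhasz}(2) gives $h(N_S)<h(N)$. The block $N_S$ is simple and
marked by Lemmas~\ref{l:simple} and~\ref{l:marked}(3). It is fillable by
induction, and so is $N$ by Proposition~\ref{p:key}.
\end{proof}

\subsection*{Proof of Theorem~\ref{t:criterion}}

Let $M$ be the sutured complement of $R$. The dual knot has infinite order in
$H_1(Y_0(K))$, so it does not lie in a ball. Hence the exterior of $K$ is
irreducible, and $M$ is a block. By~\cite[Theorem~1.5]{Ju1}, $h(M)$ is the right
hand side of~\eqref{e:rank}. The left hand side is $\hat h(M)$. Indeed,
$b_1(Y_0(K))=1$ and the relevant Chern class is not torsion, so the twisting can
be removed by rescaling the generators and the differential. As
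$\hat h(M)\ne0$, the surface $\wh R$ is incompressible and $\wh M$ is
irreducible. Thus $M$ is simple.

We claim that every simple block $M\subset Y$ with one suture is fillable.
Horizontal surfaces in $M$ are connected, since they have one boundary
component. By Lemma~\ref{l:simple}, (R4) and induction on $h$, we may assume
that $M$ is horizontally prime.

Since $Y$ is a homology sphere, $M$ has the homology of a handlebody, and
$H^1(\wh M;\Z)=H^1(M;\Z)=\Z^{2g}$. For each prime $p$ the image of
$H^1(M;\Z/p\Z)$ in
\[
H^1(R_+;\Z/p\Z)\oplus H^1(R_-;\Z/p\Z)
\]
is Lagrangian. Its intersection with either summand is isotropic, so its
projection to either summand has dimension at least $g\geq2$. Thus each of the
two restriction maps $H^1(M;\Z)\to H^1(R_\pm;\Z)$ has rank $r_p\ge2$ modulo
every prime. By the Smith normal form, the classes with primitive image under
such a map have density
\[
\prod_p(1-p^{-r_p})\ge\frac6{\pi^2}>\frac12 .
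\]
So some class is primitive on both sides, and Lemma~\ref{l:surface} gives an
admissible surface $S\subset M$.

The block $M_S$ is marked. Otherwise, let $H\subset M\setminus S$ be as in
Lemma~\ref{l:marked}(2), with $k\geq1$ boundary components. Since $H_2(M)=0$, we
have $[H]=k[R_+]$ in $H_2(M,\gamma)$. So the connected surface $H$ separates $M$.
An arc across the suture meets it $k$ times with the same sign, hence $k=1$. The
two pieces are taut, so $H$ is horizontal. It is therefore parallel to $R_+$ or
$R_-$, say to $R_+$. The component of $S$ containing $a_+$ lies in the product
region between $H$ and $R_+$. This makes $a_+$ nullhomologous in $R_+$, a
contradiction. Now $M_S$ is fillable by Lemma~\ref{l:simple} and
Proposition~\ref{p:marked}, and $M$ is fillable by Proposition~\ref{p:key}. The
claim is proved.

We return to the complement of $R$. The pair $(Y,R)$ is obtained from a Stein
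closure by regluing by some $\varphi\in\Mod(R)$. Regluing by $\Delta^n\varphi$
instead gives $(Y_{-1/n}(K),R)$. By Lemma~\ref{l:positive} and (R2), there is an
$n_K$ such that this pair is Stein for all $n\ge n_K$, and such that
$\Delta^n\varphi$ has arbitrarily long positive factorizations. Each twist
contributes a 2--handle, so the Euler characteristics of the fillings are
unbounded.

It remains to treat $-\frac1n<r<-\frac1{n+1}$, with $n\ge n_K$. Using (R1) and
(R2), plumb a positive Hopf band to $R\subset Y_{-1/n}(K)$ along a
boundary--parallel arc. This does not change the 3--manifold. One boundary
component of the new surface is isotopic to $\del R$, has surface framing $-1$,
and is nonzero in the homology of the surface. So $\del R$ has a Legendrian
representative with $\tb=-1$. Every surgery on it with rational coefficient
$s<-1$ is a sequence of Legendrian surgeries~\cite{DG}. The result is $Y_r(K)$
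with $\frac1r=\frac1s-n$, and this gives all the remaining values of $r$.\qed

\subsection*{Proof of Theorem~\ref{t:main}}

The manifold $S^3_0(K)$ is irreducible by Gabai~\cite[Corollary~8.3]{Ga3}.
Equation~\eqref{e:rank} is \cite[Corollary~4.5]{OS}. So
Theorem~\ref{t:criterion} applies.\qed

\begin{rem}
The proof of~\cite[Corollary~4.5]{OS} uses only that the ambient homology sphere
has $HF_{red}=0$; compare~\cite{Ni1}. This justifies the comment after
Theorem~\ref{t:criterion}.
\end{rem}

\section{Proof of Theorem~\ref{t:sum}}\label{s:sum}

Let $R_i$ be a minimal genus Seifert surface for $K_i$, of genus $g_i$. Let $R$
be their boundary connected sum, and let $\delta_i\subset R$ be the curve which
cuts off $R_i$. We first show that
\begin{equation}\label{e:four}
\Delta^4\ge t_{\delta_1}^j\,t_{\delta_2}^j\quad\text{in $\Mod(R)$, for all }
j\ge0 .
\end{equation}
Choose a nonseparating curve $a\subset R_2$, and a curve $a'$ such that $a$, $a'$
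and $\delta_1$ bound a pair of pants. The chain relation in $R_2$ gives
$t_{\delta_2}\ge t_a^6$. The curves $a$ and $a'$ bound a subsurface of genus $g_1$
containing $R_1$. Let $t_1,\dots,t_{2g_1+1}$ be the twists along a chain in this
subsurface whose first $2g_1$ curves lie in $R_1$. Then
\[
(t_at_{a'})^2=(t_1\cdots t_{2g_1+1})^{4g_1+4}
\ge(t_1\cdots t_{2g_1})^{4g_1+2}=t_{\delta_1}.
\]
There is a curve which meets each of $a$ and $a'$ once. If two curves meet once,
a single right--handed twist along a nonseparating curve takes the first to the
second. So a product of two such twists takes $a$ to $a'$. Each of them is
dominated by $\Delta$. By~\eqref{e:move},
\[
\Delta^2\ge t_{a'}^{6j}t_a^{-6j}=(t_at_{a'})^{6j}\,t_a^{-12j}
\ge t_{\delta_1}^{3j}\,t_{\delta_2}^{-2j}.
\]
Multiplying by the same inequality with the indices interchanged
gives~\eqref{e:four}.

For large $j$ both pairs $(S^3_{-1/j}(K_i),R_i)$ are Stein. This follows from
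Theorem~\ref{t:criterion}, or from~\cite{LP,AO} if $K_i$ is fibered. Join the two
pairs by (R1). The resulting Stein pair is obtained from $(S^3,R)$ by regluing by
$t_{\delta_1}^jt_{\delta_2}^j$. For $n\ge4$ the class
$\Delta^nt_{\delta_1}^{-j}t_{\delta_2}^{-j}$ is positive by~\eqref{e:four}.
Regluing by it shows that $(S^3_{-1/n}(K),R)$ is Stein. The other coefficients in
$[-\frac14,0)$ are obtained as in the last paragraph of the proof of
Theorem~\ref{t:criterion}.\qed

\begin{thebibliography}{99}\small
\bibitem{AO} S. Akbulut, B. Ozbagci, \emph{Lefschetz fibrations on compact Stein
surfaces}, Geom. Topol. 5 (2001).
\bibitem{Av} R. Avdek, \emph{Liouville hypersurfaces and connect sum
cobordisms}, J. Symplectic Geom. 19 (2021); arXiv:1204.3145.
\bibitem{BEV} K. Baker, J. Etnyre, J. Van Horn-Morris, \emph{Cabling, contact
structures and mapping class monoids}, J. Differential Geom. 90 (2012).
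\bibitem{BMV} R.\,\.I. Baykur, N. Monden, J. Van Horn-Morris, \emph{Positive
factorizations of mapping classes}, Algebr. Geom. Topol. 17 (2017).
\bibitem{Bo} J. Bowden, \emph{Approximating $C^0$--foliations by contact
structures}, Geom. Funct. Anal. 26 (2016).
\bibitem{DKP} E. Dalyan, M. Korkmaz, M. Pamuk, \emph{Arbitrarily long
factorizations in mapping class groups}, Int. Math. Res. Not. (2015).
\bibitem{DG} F. Ding, H. Geiges, \emph{A Legendrian surgery presentation of
contact 3--manifolds}, Math. Proc. Cambridge Philos. Soc. 136 (2004).
\bibitem{El} Y. Eliashberg, \emph{Topological characterization of Stein
manifolds of dimension $>2$}, Internat. J. Math. 1 (1990).
\bibitem{ET} Y. Eliashberg, W. Thurston, \emph{Confoliations}, Amer. Math. Soc.,
1998.
\bibitem{Ga1} D. Gabai, \emph{Foliations and the topology of 3--manifolds},
J. Differential Geom. 18 (1983).
\bibitem{Ga2} D. Gabai, \emph{Foliations and the topology of 3--manifolds II},
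J. Differential Geom. 26 (1987).
\bibitem{Ga3} D. Gabai, \emph{Foliations and the topology of 3--manifolds III},
J. Differential Geom. 26 (1987).
\bibitem{Gh} P. Ghiggini, \emph{Strongly fillable contact 3--manifolds without
Stein fillings}, Geom. Topol. 9 (2005).
\bibitem{GHV} P. Ghiggini, K. Honda, J. Van Horn-Morris, \emph{The vanishing of
the contact invariant in the presence of torsion}, arXiv:0706.1602.
\bibitem{Go} R. Gompf, \emph{Handlebody construction of Stein surfaces}, Ann. of
Math. 148 (1998).
\bibitem{Ho} K. Honda, \emph{On the classification of tight contact structures
I}, Geom. Topol. 4 (2000).
\bibitem{Ju1} A. Juh\'asz, \emph{Floer homology and surface decompositions},
Geom. Topol. 12 (2008).
\bibitem{Ju2} A. Juh\'asz, \emph{The sutured Floer homology polytope}, Geom.
Topol. 14 (2010).
\bibitem{KR} W. Kazez, R. Roberts, \emph{$C^0$ approximations of foliations},
Geom. Topol. 21 (2017).
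\bibitem{KM} P. Kronheimer, T. Mrowka, \emph{Knots, sutures, and excision},
J. Differential Geom. 84 (2010).
\bibitem{KLT} \c C. Kutluhan, Y.-J. Lee, C. Taubes, \emph{HF=HM, I--V}, Geom.
Topol. 24 (2020).
\bibitem{LR} T. Li, R. Roberts, \emph{Taut foliations in knot complements},
Pacific J. Math. 269 (2014).
\bibitem{LWZ} Z. Li, S. Wan, H. Zhou, \emph{Surgeries on knots and tight contact
structures}, arXiv:2510.05294.
\bibitem{LS} P. Lisca, A. Stipsicz, \emph{Contact Ozsv\'ath--Szab\'o invariants
and Giroux torsion}, Algebr. Geom. Topol. 7 (2007). Numbering as in the 2006
preprint.
\bibitem{LP} A. Loi, R. Piergallini, \emph{Compact Stein surfaces with boundary
as branched covers of $B^4$}, Invent. Math. 143 (2001).
\bibitem{Ni1} Y. Ni, \emph{Non-separating spheres and twisted Heegaard Floer
homology}, arXiv:0902.4034.
\bibitem{Ni2} Y. Ni, \emph{Some applications of Gabai's internal hierarchy},
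Adv. Math. 250 (2014); arXiv:1111.0914.
\bibitem{OS} P. Ozsv\'ath, Z. Szab\'o, \emph{Holomorphic disks and knot
invariants}, Adv. Math. 186 (2004).
\end{thebibliography}

\end{document}
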